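\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\In}{in}
\DeclareMathOperator{\Out}{out}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\A}{\mathcal{A}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\title[Murphy's law for closures of Newton strata]{Murphy's law for closures of Newton strata in Iwahori double cosets and Ekedahl-Oort strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

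\begin{document}

\begin{abstract}
We study the closures of Newton strata inside one Iwahori double coset, and inside one Ekedahl-Oort stratum of the moduli space of abelian varieties. We prove that the set of Newton polygons to which a point can be deformed may encode any representable matroid. As a consequence, every singularity occurs on an intersection of such closures, up to smooth factors and perfection. Moreover, the way in which the closures meet depends on the characteristic, so it cannot be described in terms of the affine Weyl group. We give explicit examples for $\GL_8$ and for abelian varieties of dimension $207$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a general linear group or a group of symplectic similitudes over $F=\mathbb F_q(\!(t)\!)$ or $F=\mathbb Q_p$. Let $\breve F$ be the completed maximal unramified extension of $F$, with Frobenius $\sigma$ and residue field $k$ of characteristic $p$.

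Up to $\sigma$-conjugation, an element of $G(\breve F)$ is determined by its Newton polygon. A family $Y$ of such elements, or of abelian varieties, thus decomposes into Newton strata $\N_\nu\subseteq Y$. To know the closures of the strata means to know, for each point $z\in Y$, the set
\begin{equation*}
\Sigma(z)=\{\nu\mid z\in\overline{\N_\nu}\}
\end{equation*}
of Newton polygons to which $z$ can be deformed inside $Y$.

At hyperspecial level the answer is the one predicted by Grothendieck: $\Sigma(z)$ consists of all polygons between that of $z$ and the generic one. This is due to Oort \cite{O1,O2} for the moduli space $\A_g$ of principally polarized abelian varieties, and to Viehmann \cite{V1} for hyperspecial double cosets in loop groups.

This paper is about two finer kinds of families. The first are the double cosets $IxI$, where $I$ is an Iwahori subgroup and $x$ lies in the extended affine Weyl group $\widetilde W$. The second are the Ekedahl-Oort strata of $\A_g$ \cite{O3}, for which $\Sigma(z)$ describes the deformations of an abelian variety with constant $p$-torsion. The generic Newton polygon of such a family is known by work of Harashita \cite{Ha} and Viehmann \cite{V2}. Non-emptiness and dimensions of the Newton strata are intricate, see \cite{Sch,GLP,Sh,Sa} for recent results. Still, by a theorem of He \cite{He} they are computed by an algorithm in $\widetilde W$, and in particular they do not depend on $p$.

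Much less is known about closures. The analogue of Grothendieck's prediction holds in $IxI$ for $\SL_3$ by Beazley \cite{B}, and for cordial $x$ by Mili\'cevi\'c and Viehmann \cite{MV}. Trentin and Viehmann \cite{TV} proved that it fails in general. Starting from the non-equidimensional affine Deligne-Lusztig varieties of G\"ortz and He \cite{GH}, they found Newton strata in $IxI$ whose closures are not unions of strata. This leaves the question of what the closures are. In view of He's theorem one might hope to refine the Newton strata to a true stratification governed by $\widetilde W$.

We show that this is impossible, and that the closures obey Murphy's law in the sense of Vakil \cite{Va}. In Theorem \ref{thm:main} we construct, for $r\ge3$ and $m\ge r$, an Iwahori double coset, an Ekedahl-Oort stratum, and Newton polygons $\nu_J$ indexed by the subsets $J$ of $\{1,\dots,m\}$, with the following property. Let $M$ be any loopless matroid of rank $r$ on $\{1,\dots,m\}$. Then the locus of points $z$ such that
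\begin{equation*}
\nu_J\in\Sigma(z)\iff J\text{ does not span }M
\end{equation*}
is the realization space of $M$, up to smooth surjections and perfection. Together with Mn\"ev's universality theorem this gives our main result, Corollary \ref{cor:main}.

\begin{quote}\itshape
Let $Z$ be an affine scheme of finite type over $\mathbb Z$. There are an integer $g$, an Ekedahl-Oort type and Newton polygons $\nu_i$, $\nu'_j$ such that for every prime $p$, the subset
$\bigcap_i\overline{\N_{\nu_i}}\setminus\bigcup_j\overline{\N_{\nu'_j}}$
of the corresponding stratum of $\A_g$ is smoothly equivalent to the perfection of $Z_k$. The same holds for Iwahori double cosets in $\GL_g$ and in $\GSp_{2g}$.
\end{quote}

Thus intersections of closures have arbitrary singularities, and the set of primes for which an inclusion $\bigcap_i\overline{\N_{\nu_i}}\subseteq\bigcup_j\overline{\N_{\nu'_j}}$ holds can be any finite or cofinite set.

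The proof rests on a result about all Ekedahl-Oort types, Proposition \ref{prop:minor}. It shows that certain break points of the Newton polygon are present if and only if explicit minors of a generic matrix are non-zero. In Section \ref{sec:4} we choose the type in such a way that these minors are $\varphi_1(u),\dots,\varphi_m(u)$, for a variable vector $u$ and variable linear forms $\varphi_s$. All of them vanish at $u=0$, but there the closures of the strata still detect which of the forms have a common non-trivial zero.

The elements $x$ obtained in this way are minuscule. In Section \ref{sec:5} we prove a similar theorem for elements lying arbitrarily deep in a Weyl chamber, which is the setting of the example in \cite{TV}. There the dependence on $p$ already appears for $\GL_8$.

\section{Notation and review of previous results}\label{sec:2}

\subsection{Notation}
Let $F$, $\breve F$, $\sigma$ and $k$ be as above. Let $\epsilon$ be the uniformizer $t$ or $p$, let $\mathcal O$ be the ring of integers of $\breve F$, and let $\val$ be the valuation with $\val(\epsilon)=1$. The group $G$ is $\GL_h$ or $\GSp_{2g}\subset\GL_{2g}$. We put $K=G(\mathcal O)$ and write $K_l$ for the kernel of reduction modulo $\epsilon^l$. The Iwahori subgroup $I\subset K$ is the preimage of the standard Borel subgroup. We fix a level structure prime to $p$, and regard $\A_g$ as a scheme over $k$.

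The Newton polygon $\nu_b$ of $b\in G(\breve F)$ is the convex function with $\nu_b(0)=0$ whose slopes are those of the isocrystal $b\sigma$, in increasing order. Its break points are integral, and it goes up under specialization \cite[2.3.1]{Ka}. For an integer $d$, the value $\nu_b(d)$ is the smallest slope of $(\bigwedge^d b)\sigma$. The smallest slope of an isocrystal $A\sigma$ is
\begin{equation}\label{eq:slope}
\lim_{a\to\infty}\tfrac1a\val\big(A\,\sigma(A)\cdots\sigma^{a-1}(A)\big),
\end{equation}
where the valuation of a matrix is the minimum over its entries. Indeed, this limit is invariant under $\sigma$-conjugation, and can be evaluated on the Dieudonn\'e-Manin normal form.

On a given $K$-double coset, $\nu_b$ only depends on $K_lb$ if $l$ is large. This follows from the slope estimate \cite[1.4.3]{Ka}, compare also \cite[Prop.~3.5]{MV}. Geometric statements about $IxI$ and similar sets refer to their quotients by such a $K_l$, with $l\geq 2$.

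All schemes over $k$ are replaced by their perfections, and \emph{smooth} means perfectly smooth, see \cite[App.~A]{Z}. Smooth morphisms are open, so taking preimages under them commutes with taking closures. We call $Z_1$ and $Z_2$ \emph{smoothly equivalent} if there is a scheme with smooth surjections onto both. This is an equivalence relation. It preserves non-emptiness, and it preserves the set of singularities that occur, up to smooth factors and perfection.

\subsection{Ekedahl-Oort strata and Iwahori double cosets}\label{sec:EO}
Let $y\in G(F)$ be a monomial matrix whose non-zero entries are $1$ or $\epsilon$. Let $\mathcal T_y$ be the union of the $K$-$\sigma$-conjugates of $K_1yK_1$, or equivalently of $K_1y$. By \cite[Thm.~1.1]{V2}, the set $\mathcal T_y$ contains a distinguished element $x\in\widetilde W$, and $IxI\subseteq\mathcal T_y$. As $y$ is monomial, the inductive construction of $x$ in loc.~cit.\ takes place in $\widetilde W$. Hence $x$ does not depend on $F$.

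If $G=\GSp_{2g}$ and $F=\mathbb Q_p$, we denote by $\mathcal E_y\subseteq\A_g$ the locus where the Frobenius of the Dieudonn\'e module lies in $\mathcal T_y\sigma$. This is the Ekedahl-Oort stratum indexed by $x$.

\begin{lem}\label{lem:transfer}
Let $Y$ be $IxI$ or, if $y\in\GSp_{2g}(\mathbb Q_p)$ has similitude factor $p$, the stratum $\mathcal E_y$. There is a scheme $T$ with smooth surjections $Y\leftarrow T\rightarrow K_1y$ such that the two images of any point have the same Newton polygon.
\end{lem}

\begin{proof}
The group $\bar K=K/K_{l+1}$ acts on $K_l\backslash KyK$ by $\sigma$-conjugation. Let $\mathfrak X=[(K_l\backslash\mathcal T_y)/\bar K]$. It suffices to show that $Y$ and $K_1y$ are smooth and surjective over $\mathfrak X$, for then we can take the fiber product as $T$.

The quotient $O=K_1\backslash\mathcal T_y$ is a single $\bar K$-orbit. So $[O/\bar K]$ is the classifying stack of the stabilizer, which is smooth like every perfect algebraic group. Therefore each non-empty smooth subscheme of $O$ is smooth and surjective over $[O/\bar K]$. We apply this to the point $K_1y$ and to the homogeneous space $K_1\backslash IxI$. Base change along $\mathfrak X\to[O/\bar K]$ proves the claim for $K_1y$ and $IxI$.

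By Hoff's theorem \cite[Prop.~1.4, Thm.~1.5]{Ho}, the natural morphism from $\A_g$ to the stack of $(l+1,l)$-truncated homogeneously polarized displays is smooth, and the perfection of this stack is $[(K_l\backslash KyK)/\bar K]$. The morphism is surjective, since every principally polarized Dieudonn\'e module over $k$ comes from a point of $\A_g$, see \cite[Sec.~7]{HR}. Its base change to $\mathfrak X$ is $\mathcal E_y\to\mathfrak X$.
\end{proof}

\subsection{Matroids}
We write $[m]=\{1,\dots,m\}$. For a matroid $M$ of rank $r$ on $[m]$ let $\D(M)$ be the set of subsets of rank less than $r$. It determines $M$, since the bases are the $r$-element subsets outside $\D(M)$.

The realization space $\R_M$ is the scheme over $\mathbb Z$ of tuples $(\varphi_1,\dots,\varphi_m)$ of linear forms in $r$ variables whose $r\times r$ minors are invertible for the bases of $M$, and zero otherwise. Thus a tuple of forms on $k^r$ lies in $\R_M(k)$ if and only if
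\begin{equation}\label{eq:real}
\D(M)=\{J\subseteq[m]\mid\text{the $\varphi_s$ with $s\in J$ vanish on a common line in }k^r\}.
\end{equation}
The quotient $\R_M/\GL_r$ is the matroid stratum of the Grassmannian of \cite{GGMS}. We use the universality theorem of Mn\"ev \cite{Mn} in the form proved by Lafforgue \cite[Thm.~I.14]{L}, see also \cite{C}.

\begin{thm}[Mn\"ev, Lafforgue]\label{thm:mnev}
For every affine scheme $Z$ of finite type over $\mathbb Z$ there are a loopless matroid $M$ of rank $3$ and a smooth surjection $\R_M\to Z$.
\end{thm}

In loc.~cit., the space of realizations in $\mathbb P^2$ modulo the free action of $\PGL_3$ is identified with an open subscheme of some $Z\times\mathbb A^a$ which surjects onto $Z$. The scheme $\R_M$ is a torsor over this space under $(\GL_3\times\mathbb G_m^m)/\mathbb G_m$.

\section{Break points and minors}\label{sec:3}
In this section we compute the equation for the disappearance of a break point on $K_1y$, for an arbitrary $y$ as in Section \ref{sec:EO}. As in \cite{Ka}, we detect break points on exterior powers.

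Let $\Omega$ be a finite set with a permutation $i\mapsto i^+$ and a function $\mu\colon\Omega\to\{0,1\}$. We think of it as a collection of cyclic words in the letters $0$ and $1$. Let $G$ be the general linear group of the space with basis $(e_i)_{i\in\Omega}$, and let $ye_i=\epsilon^{\mu(i)}e_{i^+}$. The elements $b$ of $K_1y$ are given by
\begin{equation}\label{eq:b}
be_i=\epsilon^{\mu(i)}\Big(e_{i^+}+\epsilon\sum_{j\in\Omega}X_{ji}e_j\Big)
\end{equation}
with arbitrary $X_{ji}\in\mathcal O$. For $S\subseteq\Omega$ let
\begin{equation*}
\In(S)=\{i^+\mid i\notin S,\ i^+\in S\},\qquad \Out(S)=\{i\mid i\in S,\ i^+\notin S\}.
\end{equation*}
These two sets have the same cardinality. We put
\begin{equation*}
c(S)=|\Out(S)|+\sum_{i\in S}\mu(i),\qquad
\Delta_S(b)=\det(X_{ji})_{j\in\In(S),\,i\in\Out(S)}\bmod\epsilon .
\end{equation*}
The sign of $\Delta_S$ plays no role, and the empty determinant is $1$.

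\begin{prop}\label{prop:minor}
Assume that for some $\theta\in\mathbb R$, the function $S'\mapsto c(S')-\theta|S'|$ on the subsets of $\Omega$ takes its minimum only at $S$. Then every $b\in K_1y$ satisfies $\nu_b(|S|)\ge c(S)$, with equality if and only if $\Delta_S(b)\neq0$.
\end{prop}

For the proof we need an elementary criterion for slope zero. Given a square matrix $A$ over $\breve F$, a \emph{path} of length $a\geq1$ is a sequence of indices $(s_0,\dots,s_a)$. Its valuation is $\sum_{i<a}\val(A_{s_{i+1}s_i})$, and it is \emph{closed} if $s_a=s_0$.

\begin{lem}\label{lem:paths}
Let $A\in\GL_D(\breve F)$ and let $s$ be an index with $A_{ss}\in\mathcal O$. Assume that every closed path which is not of the form $(s,\dots,s)$ has positive valuation. Then the smallest slope of $A\sigma$ is non-negative. It is zero if and only if $A_{ss}$ is a unit.
\end{lem}

\begin{proof}
Each entry of $A\sigma(A)\cdots\sigma^{a-1}(A)$ is a sum over the paths of length $a$ with given end points, and each summand has the valuation of its path. From such a path we can successively remove closed paths of length at most $D$, until fewer than $D$ steps remain. Hence the valuations are bounded below independently of $a$, and \eqref{eq:slope} is non-negative. If $A_{ss}$ is not a unit, then each of the at least $a/D-1$ removed paths has valuation at least $1$, so \eqref{eq:slope} is positive. If $A_{ss}$ is a unit, then so is the $(s,s)$-entry of the product for every $a$, and \eqref{eq:slope} is zero.
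\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minor}]
Let $d=|S|$. We apply Lemma \ref{lem:paths} to $A=\epsilon^{-c(S)}\bigwedge^db$, whose indices are the $d$-element subsets of $\Omega$, and to the index $S$.

Consider the submatrix of $b$ with columns $S'$ and rows $S''$. By \eqref{eq:b} its column $i$ is divisible by $\epsilon^{\mu(i)}$, and by $\epsilon^{\mu(i)+1}$ if $i^+\notin S''$. For $S'=S''=S$ we divide by these powers and reduce modulo $\epsilon$. The columns outside $\Out(S)$ become the basis vectors indexed by $S\setminus\In(S)$, and the other columns become those of $X$. Hence $A_{SS}$ is integral, with reduction $\pm\Delta_S(b)$.

Now let $(S_0,\dots,S_a)$ be a closed path. We compare it with a chain of level sets, as is customary for submodular functions \cite{Lo}. Let $f(i)$ be the number of $0\le j<a$ with $i\in S_j$, and let $T_u=\{i\mid f(i)\ge u\}$ for $1\le u\le a$. Since the path is closed, the number of $j$ with $i\in S_j$ and $i^+\notin S_{j+1}$ is at least $\max(0,f(i)-f(i^+))$. This maximum is the number of $u$ with $i\in\Out(T_u)$. Also, $f(i)$ is the number of $u$ with $i\in T_u$, so $\sum_u|T_u|=ad$. It follows that the valuation of the path is at least
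\begin{equation*}
\sum_{u=1}^a\big(c(T_u)-c(S)\big)=\sum_{u=1}^a\Big(\big(c(T_u)-\theta|T_u|\big)-\big(c(S)-\theta|S|\big)\Big).
\end{equation*}
By assumption this is positive unless all $T_u$ are equal to $S$. In that case $f$ is equal to $a$ on $S$, and all $S_j$ are equal to $S$.
\end{proof}

\section{Matroids and closure relations}\label{sec:4}
We now choose words for which the minors of Proposition \ref{prop:minor} have one column in common, and we compute the resulting closures.

\subsection{A family of cyclic words}
Fix $m\ge r\ge3$. Let
\begin{equation*}
\rho=r-1,\qquad n=(m+1)\rho+1,\qquad h_i=n+3-i\quad(0\le i\le n),\qquad g=\sum_{i=0}^nh_i .
\end{equation*}
Thus the $h_i$ are consecutive decreasing integers ending with $h_n=3$. We divide $\{0,\dots,n\}$ into the $r$ classes
\begin{equation*}
C_0=\{0,n\},\qquad C_a=\{a,a+\rho,\dots,a+m\rho\}\quad(1\le a\le\rho).
\end{equation*}
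To a class with elements $i_0<\dots<i_\tau$ we attach the cyclic word
\begin{equation*}
1\,0^{h_{i_0}}\ 1\,0^{h_{i_1}-1}\cdots1\,0^{h_{i_{\tau-1}}-1}\ 1\,0^{h_{i_\tau}-2},
\end{equation*}
read from left to right. Its runs of zeros are non-empty, and we call them $Q_{i_0},\dots,Q_{i_\tau}$. Let $\Omega$ be the set of positions in these $r$ words. It has $g$ elements, and it defines a matrix $y_0\in\GL_g(F)$ as in Section \ref{sec:3}. We treat two cases at the same time.
\begin{itemize}
\item[(A)] $G=\GL_g$ and $y=y_0$.
\item[(C)] $G=\GSp_{2g}$ and $y=\operatorname{diag}(y_0,\epsilon\cdot{}^ty_0^{-1})$, with respect to a decomposition into two dual Lagrangian subspaces. As an element of $\GL_{2g}$, this corresponds to $\Omega\sqcup\Omega^*$, where $\Omega^*$ is a copy of $\Omega$ with $0$ and $1$ interchanged.
\end{itemize}

For $A\subseteq\{0,\dots,n\}$ let $S(A)\subseteq\Omega$ consist of the runs $Q_i$ with $i\in A$, and of those letters $1$ whose two neighbours both lie in these runs. Let $S_j=S(\{0,\dots,j\})$ and $d_j=h_0+\dots+h_j$.

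\begin{lem}\label{lem:min}
Let $0\le j\le n$. Then $|S_j|=d_j$ and $c(S_j)=j+1$. In both cases, $S_j$ is the unique minimizer of $c(S)-\theta|S|$ for $1/h_j<\theta<1/(h_j-1)$.
\end{lem}

\begin{proof}
We have $0<\theta<1/2$, and the function is a sum of contributions from the individual words. In $\Omega^*$ no two zeros are adjacent. So for $S\subseteq\Omega^*$, each zero in $S$ lies in $\Out(S)$ or is followed by a $1$ in $S$. This gives $|S|\le2c(S)$, and hence a minimizer does not meet $\Omega^*$.

Let $S\subseteq\Omega$ be a minimizer. The value of $c$ does not increase if we add a $0$ having a neighbour in $S$, or a $1$ having both neighbours in $S$. It drops by at least $1$ if we remove a $1$ having a neighbour outside $S$. Each of these operations would lower $c(S)-\theta|S|$. Hence $S=S(A)$ for some $A$.

Each run in $S(A)$ either is followed by a $1$ in $S(A)$ or ends with an element of $\Out(S(A))$. This accounts for all letters $1$ in $S(A)$ and for all of $\Out(S(A))$. Hence $c(S(A))=|A|$. If $A$ is contained in one class $\{i_0<\dots<i_\tau\}$, we also obtain
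\begin{equation*}
|S(A)|=\sum_{i\in A}(|Q_i|+1)-|\Out(S(A))|=\sum_{i\in A}h_i+\mathbf 1_A(i_0)-\mathbf 1_A(i_\tau)-|\Out(S(A))| .
\end{equation*}
Here $\Out(S(A))$ is non-empty unless $A$ is empty or the whole class. Thus $|S(A)|\le\sum_{i\in A}h_i$, with equality if $A$ is an initial segment of the class. Summing over the classes, we get for all $A$
\begin{equation*}
c(S(A))-\theta|S(A)|\ge\sum_{i\in A}(1-\theta h_i),
\end{equation*}
with equality for $A=\{0,\dots,j\}$. This $A$ is the unique minimizer of the right hand side.
\end{proof}

We write $\Delta_j=\Delta_{S_j}$ and describe these minors. Let $a_0,\dots,a_\rho$ be the first letters of $Q_0,\dots,Q_\rho$, and let $z_i$ be the last letter of $Q_i$. For $b\in K_1y$ as in \eqref{eq:b} and $0\le i\le m\rho$ we put
\begin{equation*}
u_i=(X_{a_0z_i},\dots,X_{a_\rho z_i})\bmod\epsilon\ \in k^r .
\end{equation*}
In both cases the Lie algebra $K_1/K_2$ of $G$ surjects onto the space of $\Omega\times\Omega$ matrices. Hence the map
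\begin{equation}\label{eq:u}
K_1y\longrightarrow U=(k^r)^{m\rho+1},\qquad b\longmapsto(u_0,\dots,u_{m\rho})
\end{equation}
is smooth and surjective. We have $\Delta_n=1$. For $0\le j<n$ let
\begin{equation*}
E_j=\{i\mid 1\le i\le m\rho,\ j-\rho<i\le j\}.
\end{equation*}
Then $\Out(S_j)$ consists of $z_0$ and the $z_i$ with $i\in E_j$, and $\In(S_j)\subseteq\{a_0,\dots,a_\rho\}$. So $\Delta_j$ is a maximal minor of the matrix with columns $u_0$ and $u_i$, $i\in E_j$. In particular, for $s\in[m]$ we have
\begin{equation}\label{eq:phi}
\Delta_{s\rho}=\pm\varphi_s(u_0),\qquad\text{where}\quad\varphi_s=\det(\,\cdot\,,u_{(s-1)\rho+1},\dots,u_{s\rho}).
\end{equation}

Let $P_{-1}=(0,0)$ and $P_j=(d_j,j+1)$ for $0\le j\le n$. For $J\subseteq[m]$ let $\nu_J$ be the convex polygon on $[0,g]$ whose vertices are the $P_j$ with $j\notin\rho J$. In case (C) we extend it to a symmetric polygon on $[0,2g]$. Thus $\nu_\emptyset$ has slopes $1/h_0,\dots,1/h_n$ on $[0,g]$. To obtain $\nu_J$, one replaces the two slopes $1/h_{s\rho}$ and $1/h_{s\rho+1}$ by $2/(2h_{s\rho}-1)$ for each $s\in J$.

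\begin{lem}\label{lem:strata}
An element $b\in K_1y$ has Newton polygon $\nu_J$ if and only if its image under \eqref{eq:u} lies in
\begin{equation*}
U_J=\{u\in U\mid \Delta_j(u)=0\text{ for }j\in\rho J,\text{ and }\Delta_j(u)\ne0\text{ for all other }j\}.
\end{equation*}
\end{lem}

\begin{proof}
By Proposition \ref{prop:minor} and Lemma \ref{lem:min}, the polygon $\nu_b$ passes through $P_j$ if $\Delta_j\ne0$, and strictly above $P_j$ otherwise. So the condition is necessary.

Assume that it holds. Every word contains a $1$, so $b\sigma$ is nilpotent modulo $\epsilon$, and $\nu_b$ is strictly increasing. Since break points are integral, $\nu_b$ is linear between $P_{j-1}$ and $P_j$ whenever it contains both points. Let $j\in\rho J$. As $\rho\ge2$, the polygon contains $P_{j-1}$ and $P_{j+1}$. A break point between them has the form $(d,j+1)$ with $d\in\mathbb Z$. We have $d<d_j$ because $\nu_b$ passes above $P_j$. On the other hand, the segment from $P_{j-1}$ to $P_{j+1}$ has midpoint $(d_j-\frac12,j+1)$, so convexity forces $d>d_j-\frac12$. Hence there is no such break point. Thus $\nu_b=\nu_J$ on $[0,g]$, and in case (C) the rest follows by symmetry.
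\end{proof}

\begin{prop}\label{prop:closure}
The closure of $U_J$ in $U$ is the set $V_J$ of all $u$ for which there is a line $L\subset k^r$ with $u_0\in L$ and $\varphi_s(L)=0$ for all $s\in J$.
\end{prop}

\begin{proof}
Consider the variety of pairs $(L,u)$ as in the statement. It maps $\GL_r$-equivariantly to $\mathbb P^{r-1}$. The condition $\varphi_s(L)=0$ says that the $\rho$ vectors $u_i$, $i\in E_{s\rho}$, are dependent in $k^r/L$. This defines an irreducible hypersurface, and the sets $E_{s\rho}$ are disjoint. So the fibers over $\mathbb P^{r-1}$ are irreducible, and hence so is the variety of pairs. Its image $V_J$ under the proper projection to $U$ is closed and irreducible.

On $U_J$ we have $\Delta_0\neq0$ and therefore $u_0\neq0$. By \eqref{eq:phi}, $U_J$ is thus the open subset of $V_J$ on which the $\Delta_j$ with $j\notin\rho J$ are non-zero. It remains to show that no such $\Delta_j$ vanishes on all of $V_J$. This is clear for $j=n$. For $j<n$, choose $u_0$ and the $u_i$ with $i\in E_j$ such that $\Delta_j\ne0$, and let all other $u_i$ be zero. For $s\in J$ the set $E_{s\rho}$ is not contained in $E_j$, so $\varphi_s=0$. Hence this point lies in $V_J$.
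\end{proof}

\subsection{Universality}
Let $x\in\widetilde W$ be the element attached to $y$ in Section \ref{sec:EO}. Note that $g$, $x$ and the polygons $\nu_J$ only depend on $r$ and $m$ and on the case (A) or (C).

\begin{thm}\label{thm:main}
Let $Y$ be the double coset $IxI$ in $\GL_g$ or in $\GSp_{2g}$, or the Ekedahl-Oort stratum $\mathcal E_y\subset\A_g$. For $J\subseteq[m]$ let $\N_J\subseteq Y$ be the Newton stratum of $\nu_J$. Then for every loopless matroid $M$ of rank $r$ on $[m]$, the locally closed subscheme
\begin{equation*}
Y_M=\bigcap_{J\in\D(M)}\overline{\N_J}\ \setminus\bigcup_{J\notin\D(M)}\overline{\N_J}
\end{equation*}
of $Y$ is smoothly equivalent to $\R_{M,k}$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:transfer} and \eqref{eq:u} there are smooth surjections $Y\leftarrow T\rightarrow U$. By Lemma \ref{lem:strata}, $\N_J$ and $U_J$ have the same preimage in $T$. Hence so do their closures $\overline{\N_J}$ and $V_J$. Thus $Y_M$ is smoothly equivalent to
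\begin{equation*}
U_M=\{u\in U\mid u\in V_J\text{ if and only if }J\in\D(M)\}.
\end{equation*}
If $u_0\ne0$, the line in Proposition \ref{prop:closure} has to be $ku_0$, and the set of $J$ with $u\in V_J$ is stable under unions. But $\D(M)$ contains all one-element subsets and does not contain $[m]$. So $u_0=0$ on $U_M$. Comparing Proposition \ref{prop:closure} with \eqref{eq:real}, we find
\begin{equation*}
U_M=\{u\in U\mid u_0=0,\ (\varphi_1,\dots,\varphi_m)\in\R_{M,k}\}.
\end{equation*}
Since $M$ has no loops, all $\varphi_s$ are non-zero on $\R_{M,k}$. The map
$(v_1,\dots,v_\rho)\mapsto\det(\,\cdot\,,v_1,\dots,v_\rho)$
from linearly independent $\rho$-tuples to non-zero linear forms is an equivariant map between homogeneous spaces under $\SL_r$. It is therefore smooth and surjective. The $\varphi_s$ depend on disjoint sets of variables, so $U_M\to\R_{M,k}$ is smooth and surjective as well.
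\end{proof}

\begin{cor}\label{cor:main}
Each of the following statements holds for Iwahori double cosets in general linear groups, for Iwahori double cosets in groups of symplectic similitudes, and for Ekedahl-Oort strata of the spaces $\A_g$.
\begin{enumerate}
\item Let $Z$ be an affine scheme of finite type over $\mathbb Z$. There are $g$, $x$ and finitely many Newton polygons $\nu_i$, $\nu'_j$, independent of $F$, such that the subscheme $\bigcap_i\overline{\N_{\nu_i}}\setminus\bigcup_j\overline{\N_{\nu'_j}}$ of the corresponding space $Y$ is smoothly equivalent to $Z_k$.
\item Up to smooth factors and perfection, every singularity of a variety over $k$ occurs on an intersection of closures of Newton strata in some $Y$.
\item Let $\mathcal P$ be a finite or cofinite set of primes. There are $g$, $x$, $\nu_i$ and $\nu'_j$ such that $\bigcap_i\overline{\N_{\nu_i}}\subseteq\bigcup_j\overline{\N_{\nu'_j}}$ holds in $Y$ if and only if $p\in\mathcal P$.
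\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Theorems \ref{thm:mnev} and \ref{thm:main}. An affine variety over $k$ has a model $Z$ over a finite field, and is then open and closed in $Z\otimes_{\mathbb Z}k$. Since the subscheme in (1) is open in $\bigcap_i\overline{\N_{\nu_i}}$, this proves (2). For (3) apply (1) to $\operatorname{Spec}\mathbb Z[1/a]$ or $\operatorname{Spec}\mathbb Z/a$ for a suitable integer $a$.
\end{proof}

\begin{rem}\label{rem:strat}
Suppose that the Newton strata of $Y$ are divided into finitely many non-empty locally closed pieces, such that the closure of each piece is a union of pieces. The partially ordered set of pieces, together with the Newton polygon of each piece, determines which inclusions as in (3) hold. So in general these data cannot be chosen independently of $p$, and in particular they cannot be read off from $\widetilde W$.

The number of closures used in Corollary \ref{cor:main} grows with $Z$. Our results do not decide whether the relation $\overline{\N_\nu}\cap\N_{\nu'}\ne\emptyset$ between just two strata can depend on $p$.
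\end{rem}

\subsection{An explicit example}
\begin{ex}\label{ex:fano}
Let $r=3$ and $m=7$. Then $g=207$, and the three words are
\begin{gather*}
1\,0^{20}\,1\,0,\qquad
1\,0^{19}\,1\,0^{16}\,1\,0^{14}\,1\,0^{12}\,1\,0^{10}\,1\,0^{8}\,1\,0^{6}\,1\,0^{3},\\
1\,0^{18}\,1\,0^{15}\,1\,0^{13}\,1\,0^{11}\,1\,0^{9}\,1\,0^{7}\,1\,0^{5}\,1\,0^{2}.
\end{gather*}
The slopes of $\nu_\emptyset$ below $\frac12$ are $\frac1{20},\frac1{19},\dots,\frac13$. In $\nu_J$, the slopes $\frac1{20-2s}$ and $\frac1{19-2s}$ are replaced by $\frac2{39-4s}$ for $s\in J$. Let $M$ be the Fano matroid, whose dependent triples are
\begin{equation*}
125,\quad136,\quad234,\quad147,\quad267,\quad357,\quad456 .
\end{equation*}
It is realizable over $k$ if and only if $p=2$. The matroid in which $456$ is declared to be a basis is realizable if and only if $p\neq2$.

Consider the principally polarized abelian varieties in $\mathcal E_y$ which deform inside $\mathcal E_y$ to $\nu_J$ for the first six triples $J$, and for no triple outside the list. By Lemma \ref{lem:transfer} and Proposition \ref{prop:closure}, they exist for all $p$ and correspond to the realizations of these two matroids. If $p=2$, all of them also deform to $\nu_{456}$. If $p\ne2$, none of them does.
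\end{ex}

\section{Regular double cosets}\label{sec:5}
For elements $x$ far from the walls of the Weyl chambers, Newton strata are related to semi-infinite orbits, see \cite{Sch}. In the elementary form needed here, this means that Newton polygons close to the generic one are given by valuations of principal minors. We use this to realize matroids for such $x$, and this time we prescribe the whole set $\Sigma(z)$.

Let $2\le r<m$ and $G=\GL_{m+1}$. Let $B$ and $B^-$ be the groups of upper and lower triangular matrices over $k$. Choose $\lambda\in\mathbb Z^{m+1}$ with $\lambda_{j+1}-\lambda_j\ge3$ for all $j$. Let $w$ and $v$ be the permutation matrices such that $w\beta v$ arises from a matrix $\beta$ by listing
\begin{align*}
&\text{the rows in the order}&&1,\dots,r,\ r+2,\dots,m+1,\ r+1,\\
&\text{the columns in the order}&&r+1,\ m+1,m,\dots,r+2,\ r,r-1,\dots,1 .
\end{align*}
We put $x=v\epsilon^\lambda w$. In this section let $d_j=\lambda_1+\dots+\lambda_j$, and for $J\subseteq[m]$ let $\nu_J$ be the polygon with vertices $(j,d_j+\mathbf 1_J(j))$ for $0\le j\le m+1$. By the assumption on $\lambda$ it is convex. For the same reason, a Newton polygon between $\nu_\emptyset$ and $\nu_{[m]}$ has a break point at each $j\in[m]$, and so it is one of the $\nu_J$.

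\begin{thm}\label{thm:regular}
Let $M$ be a matroid of rank $r$ on $[m]$ without loops or parallel elements, in which the first $r$ and the last $r$ elements form bases. Then the locus of $z\in IxI$ with
\begin{equation*}
\Sigma(z)=\{\nu_J\mid J\in\D(M)\}\cup\{\nu_{[m]}\}
\end{equation*}
lies in the Newton stratum of $\nu_{[m]}$, and is smoothly equivalent to $\R_{M,k}$.
\end{thm}

\begin{proof}
For $i_1,i_2\in I$, the element $i_1xi_2$ is $\sigma$-conjugate to $\epsilon^\lambda H$ with $H=wi_2\sigma(i_1)v$. The resulting maps from $I\times I$ to $IxI$ and to $wIv$ are smooth and surjective on finite-dimensional quotients. We may therefore replace $IxI$ by the family of elements $b=\epsilon^\lambda H$ with $H\in wIv$.

\emph{Step 1: the strata.} Let $D_j$ be the determinant of the upper left $j\times j$ block of $H$, and let $\delta=\min(1,\val(D_j))$. Consider $A=\epsilon^{-d_j-\delta}\bigwedge^jb$ and the index $S=\{1,\dots,j\}$. Then $A_{SS}=\epsilon^{-\delta}D_j$ is integral. The other entries in row $S$ have valuation at least $-1$, and all entries in the other rows have valuation at least $2$. In a closed path, each step entering $S$ from another index is preceded by a step ending outside $S$. So Lemma \ref{lem:paths} applies. It gives $\nu_b(j)=d_j+\val(D_j)$ if $\val(D_j)\le1$, and $\nu_b(j)>d_j+1$ otherwise. Thus $\nu_b$ never lies below $\nu_\emptyset$, and the Newton stratum of $\nu_J$ is
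\begin{equation*}
\N_J=\{H\mid\val(D_j)=\mathbf 1_J(j)\text{ for all }j\in[m]\}.
\end{equation*}

\emph{Step 2: their closures.} The reduction $\bar H$ of $H$ modulo $\epsilon$ runs through $wBv$. This is the set of matrices
\begin{equation*}
\begin{pmatrix}\alpha&C\\ \gamma&\eta\end{pmatrix},\qquad
\alpha\in k^r\times0\subset k^m,\quad C\in B_mw_0,\quad\gamma\in k^\times,\quad\eta\in k^{m-r}\times0,
\end{equation*}
where $B_m\subset\GL_m$ is the upper triangular subgroup and $w_0$ is the antidiagonal permutation matrix. We have $D_j(\bar H)=\varphi_j(\alpha)$. Here $\varphi_j$ is the linear form on $k^m$ sending $\alpha$ to the determinant of the first $j$ rows of $(\alpha,C_1,\dots,C_{j-1})$, and the $C_i$ are the columns of $C$. We claim that for $J\ne[m]$, the closure of $\N_J$ is the preimage of
\begin{equation*}
V_J=\{\bar H\mid\text{there is a line }L\subset k^r\text{ with }\alpha\in L\text{ and }\varphi_j(L)=0\text{ for all }j\in J\}.
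\end{equation*}
This set is closed, since $\mathbb P^{r-1}$ is proper. Its preimage contains $\N_J$, because $\alpha\ne0$ on $\N_J$.

For the converse, let $G_J\subset\GL_{m+1}(k)$ be the set of matrices whose upper left $j\times j$ block has corank $\mathbf 1_J(j)$ for all $j$. The differential of the determinant is non-zero at a matrix of corank one. Hence $\N_J$ is dense in the irreducible space of lifts of any $\bar H\in G_J\cap wBv$. Moreover, the locus $\alpha\ne0$ is dense in $V_J$, as we can move $\alpha$ along $L$. So it suffices to show that on the open subset $\mathcal B\subset wBv$ where $\alpha\neq0$, the set $G_J\cap\mathcal B$ is dense in the common zero locus of the $D_j$, $j\in J$.

We first prove this for $\GL_{m+1}$ in place of $\mathcal B$. For a permutation $u$, the $j$-th corank on $B^-uB$ is $|\{i\le j\mid u(i)>j\}|$. It is positive if and only if the simple reflection $s_j$ occurs in a reduced word for $u$. If this holds for all $j\in J$, then $u\ge u'$ in the Bruhat order, for some product $u'$ in which each $s_j$ with $j\in J$ occurs once. Then $B^-uB$ lies in the closure of $B^-u'B\subseteq G_J$.

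To pass to $\mathcal B$, it is enough to know that the multiplication $B^-\times\mathcal B\times B\to\GL_{m+1}$ is smooth. We check surjectivity of its differential at $(1,\bar H,1)$, before perfection. Let $\mathfrak b$ be the Lie algebra of $B$. The last two factors contribute $\bar H(v^{-1}\mathfrak bv+\mathfrak b)$. By the choice of $v$, this space has codimension $m-r$. It is contained in, and hence equal to, the space of matrices whose entries $(i,1)$ vanish for $r<i\le m$. Since $\alpha\neq0$, the first factor supplies these entries. This proves the claim.

\emph{Step 3: the locus attached to $M$.} The polygon of $z$ is the highest member of $\Sigma(z)$, so the locus in the theorem lies in $\N_{[m]}$. For $z\in\N_{[m]}$, all members of $\Sigma(z)$ lie between $\nu_\emptyset$ and $\nu_{[m]}$, and so are of the form $\nu_J$. If $\alpha\ne0$, all $\nu_J$ occur by Step 2. This is excluded, because $M$ has a basis different from $[m]$. By Step 2 and \eqref{eq:real}, the locus is therefore given by
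\begin{equation}\label{eq:locus}
\alpha=0,\qquad(\varphi_j|_{k^r})_{j\in[m]}\in\R_{M,k},\qquad\val(D_j)=1\text{ for all }j\in[m].
\end{equation}
Under the first two conditions all $\varphi_j$ are non-zero, so $\bar H\in G_{[m]}$. The third condition is then open, and is satisfied by some lift of each $\bar H$. Thus \eqref{eq:locus} is smoothly equivalent to the set $\mathcal C_M$ of $C\in B_mw_0$ satisfying the second condition.

Let $C\in\mathcal C_M$, and suppose that its upper left $j\times j$ minor vanishes for some $j<m$. Then $\varphi_j$ and $\varphi_{j+1}$ only involve the first $j$ coordinates, and both vanish on $C_1,\dots,C_{j-1}$. The images of these columns in $k^j$ are independent, since $\varphi_j\ne0$. So $\varphi_{j+1}$ is a multiple of $\varphi_j$, contrary to the assumption on $M$. Hence there is a unique lower triangular unipotent matrix $N$ with $NC\in B_m$, and $\varphi_j$ is a non-zero multiple of the $j$-th row of $N$.

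The map $C\mapsto N$, on the subset of $B_mw_0$ where it is defined, is a torsor under the diagonal torus over the set of lower triangular unipotent matrices in $B_mw_0B_m$. Via $N\mapsto NB_m$, this set is the open subset of the flag variety consisting of the flags opposite to both the standard flag and the reversed standard flag. The condition $C\in\mathcal C_M$ says that the $r$-dimensional member $\Lambda$ of this flag lies in the matroid stratum $\R_{M,k}/\GL_r$ of the Grassmannian. Hence $\mathcal C_M\to\R_{M,k}/\GL_r$ is smooth.

Finally, let $\Lambda$ be any point of the matroid stratum. By the assumption on the bases of $M$, it is complementary to the $(m-r)$-dimensional members of both coordinate flags. So each of the two opposition conditions defines a non-empty open subset of the irreducible variety of flags through $\Lambda$. These subsets meet, and the map is surjective.
\end{proof}

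\begin{ex}
Both matroids of Example \ref{ex:fano} satisfy the assumptions of Theorem \ref{thm:regular}. So for $G=\GL_8$, $r=3$ and every $\lambda$ as above, the collection of sets $\Sigma(z)$ with $z\in IxI$ is different for $p=2$ and for odd $p$.
\end{ex}

\end{document}
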